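\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rk}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
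\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\dg}{\delta_{geo}}

\begin{document}

\title[Counting in the Zilber-Pink conjecture]{Counting in the Zilber-Pink conjecture\\ for complex abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix an abelian variety $A$ in characteristic $0$. We prove that a subvariety $V$ of $A$ has at most $c^{1+r}$ optimal subvarieties relative to a subgroup of rank $r$, where $c$ depends only on $A$ and the degree of $V$. The exponential bound that is known for the Mordell-Lang problem therefore holds for the whole Zilber-Pink problem. Over the algebraic numbers, we also allow the points to be perturbed by points of uniformly small height.
\end{abstract}

\maketitle

\section{Introduction}

All fields in this article have characteristic $0$, apart from residue fields. A subvariety is understood to be closed and irreducible. The rank of an abelian group $\Gamma$ is the dimension of $\Gamma\otimes\Q$.

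Fix an abelian variety $A$ over an algebraically closed field $K$, together with a symmetric ample line bundle, with which we measure degrees. A coset is a translate of an abelian subvariety. We write $A^{[k]}$ for the union of the algebraic subgroups of $A$ of codimension at least $k$.

The Mordell-Lang theorem says that the points of a subvariety $V\subset A$ in a group $\Gamma$ of finite rank $r$ lie in finitely many cosets contained in $V$. R\'emond \cite{Rem00}, using work of David and Philippon \cite{DP}, showed that $c^{1+r}$ cosets suffice, where $c$ depends only on $A$ and $\deg V$. Neither the field of definition nor the height of $V$ plays a role. Dimitrov, Gao and Habegger \cite{DGH}, K\"uhne \cite{Kuh}, and Gao, Ge and K\"uhne \cite{GGK} later showed that $A$ enters only through its dimension.

The conjecture of Zilber \cite{Zil} and Pink \cite{Pink} goes much further, since it concerns the intersections of $V$ with the translates by $\Gamma$ of all algebraic subgroups at once. Habegger and Pila \cite{HP} proved it for curves over $\Qb$, and Barroero and Dill \cite{BD} reduced the general case to $K=\Qb$. A recent manuscript of OpenAI \cite{OAI1} proves it over $\Qb$, without any bound for the number of exceptional subvarieties. Our aim is to count these. We use the language of optimality from \cite{HP}.

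\begin{defn}
Let $\Gamma\subset A(K)$ be a subgroup, and let $\Gamma_{sat}$ be the group of points that have a non-zero multiple in $\End(A)\cdot\Gamma$. A coset is $\Gamma$-special if it meets $\Gamma_{sat}$. Each subvariety $W$ lies in a smallest $\Gamma$-special coset $\langle W\rangle_\Gamma$, and we put $\delta_\Gamma(W)=\dim\langle W\rangle_\Gamma-\dim W$. We call $W\subset V$ $\Gamma$-optimal for $V$ if $\delta_\Gamma(U)>\delta_\Gamma(W)$ whenever $W\subsetneq U\subset V$.
\end{defn}

For $\Gamma=0$, the finiteness of the set of optimal subvarieties is the Zilber-Pink conjecture. The $\Gamma$-optimal subvarieties of defect $0$ are the maximal $\Gamma$-special cosets in $V$, which are the subject of the Mordell-Lang theorem. Our main result treats all defects.

\begin{thm}\label{thm:main}
Let $A$ be an abelian variety over an algebraically closed field $K$ of characteristic $0$, and let $D\geq1$. There is a constant $c=c(A,D)$ with the following property. If $V\subset A$ is a subvariety of degree at most $D$ and $\Gamma\subset A(K)$ is a subgroup of finite rank $r$, then at most $c^{1+r}$ subvarieties are $\Gamma$-optimal for $V$. Each of them has degree at most $c$.
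\end{thm}

There is a companion statement in Pink's formulation, and over $\Qb$ it is stable under small perturbations. If $K=\Qb$, let $A_\varepsilon$ be the set of points of N\'eron-Tate height at most $\varepsilon$. For other fields we put $A_\varepsilon=\{0\}$.

\begin{thm}\label{thm:pink}
Let $A$ and $D$ be as above. There are $c=c(A,D)$ and $\varepsilon=\varepsilon(A,D)>0$ such that, for every subvariety $V\subset A$ of degree at most $D$ and every subgroup $\Gamma\subset A(K)$ of finite rank $r$, the set
\[ V(K)\cap\bigl(\Gamma+A^{[\dim V+1]}+A_\varepsilon\bigr) \]
is contained in the union of at most $c^{1+r}$ cosets different from $A$.
\end{thm}

If $A$ and its endomorphisms are defined over a subfield $k$, then every $k$-rational point of a quotient of $A$ lifts to the division group of $A(k)$. We thus obtain a bound of the kind asked for by Mazur that holds for all quotients simultaneously.

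\begin{cor}
Let $k\subset K$ be such a subfield and suppose that $A(k)$ has finite rank $r$. If $\deg V\leq D$, the points of $V(K)$ that become $k$-rational in some quotient $A/B$ of dimension greater than $\dim V$ lie in at most $c(A,D)^{1+r}$ cosets different from $A$. The constant is independent of $k$.
\end{cor}

Let us compare these statements with earlier work. Effective proofs of the Zilber-Pink conjecture for mixed Shimura varieties have just been announced by Alp\"oge with a collaborator and by OpenAI \cite{OAI2}; see the introduction of \cite{DO}. Applied to fibered powers and to $V\times\{(\gamma_1,\dots,\gamma_r)\}\subset A^{1+r}$, that conjecture yields uniform bounds for each fixed $r$, as in Stoll's work \cite{Sto} on curves. However, the ambient variety then changes with $r$, so this reduction leaves the growth in $r$ open, and it does not apply to points of small height. Aslanyan \cite{Asl} deduced from the Mordell-Lang theorem finiteness results for those atypical subvarieties whose smallest coset is $\Gamma$-special. With the trivial subgroup in place of $A^{[\dim V+1]}$, Theorem \ref{thm:pink} is a form of the theorem of Poonen \cite{Poo} and Zhang \cite{Zha00}, which was made uniform by Ge \cite{Ge}. With subgroups of positive dimension, such thickened intersections were studied under additional hypotheses by R\'emond \cite{Rem09} and Viada \cite{Via}. We know of no earlier bound of the shape $c^{1+r}$ for arbitrary $V$. On the other hand, our constants are not explicit, and we do not show that they depend on $A$ only through its dimension.

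The difficulty is already visible when $V$ is a product of two curves and one counts the pairs $(x,y)\in V$ with $x-ny\in\Gamma$ for some $n$. The heights of $x$ and $y$ may have very different sizes. The points need not lie in $\Gamma$ and can span a group of large rank. Finally, the height of $V$ may be as large as that of the points.

We organize the different sizes by means of an ultraproduct. The arithmetic input is Theorem \ref{thm:rank}, which bounds from below the rank of the directions of points that live at different scales. For $A$ over $\Qb$, it is essentially a reformulation of the ``auxiliary sequence theorem'' of \cite{OAI1}. Sections \ref{sec:vojta} and \ref{sec:rank} follow the strategy of that manuscript, which combines the methods of Vojta \cite{Voj} and Faltings \cite{Fal} with those of Ullmo \cite{Ull} and Zhang \cite{Zha98}. We need the theorem for varying specializations of $A$, so we prove it in full, and no result of \cite{OAI1} or \cite{OAI2} is assumed. The specializations are provided by Lemma \ref{lem:spec}, which preserves a form of Northcott's theorem.

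The counting argument in Section \ref{sec:pink} is the main new step. We center $V$ separately in each quotient of $A$ in which its image has finite stabilizer. A covering argument in the tradition of Mumford and R\'emond, which costs a factor $c^{1+r}$, then makes the $\Gamma$-components of the normalized points constant. Only after this do we apply Ramsey's theorem, so that its cost does not depend on $r$. It produces a tower of quotients along which $M$ of the points contribute rank at least $M\codim V-O(1)$, whereas the subgroups allow at most $M(\codim V-1)+O(1)$.

\section{Preliminaries}

\subsection{Defect and optimality}

The \emph{direction} $H_V$ of a subvariety $V$ of an abelian variety is the smallest abelian subvariety that has a translate containing $V$. The geodesic defect is $\dg(V)=\dim H_V-\dim V$. We call $V$ \emph{transverse} if $H_V$ is the whole ambient variety.

The subvarieties of $A$ of degree at most $D$ form finitely many algebraic families. Their images under a fixed homomorphism, and similar constructions, therefore have \emph{bounded} degree, by which we mean bounded in terms of $A$ and $D$. In particular $H_V$, which is the sum of $\dim A$ copies of $V-V$, has bounded degree and so belongs to a finite set.

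\begin{lem}\label{lem:inter}
The components of an intersection of two $\Gamma$-special cosets are $\Gamma$-special.
\end{lem}

\begin{proof}
Suppose that $\gamma+B$ meets $\gamma'+B'$, where $\gamma,\gamma'\in\Gamma_{sat}$. There are $N\geq1$ and $f,f'\in\End(A)$ with images in $B,B'$ such that $f+f'=N$ on $B+B'$. Choose $\gamma''\in B+B'$ with $N\gamma''=\gamma'-\gamma$. Then $\gamma+f(\gamma'')=\gamma'-f'(\gamma'')$ is a point of $\Gamma_{sat}$ in the intersection. The components of the intersection differ by torsion points.
\end{proof}

\begin{lem}\label{lem:degree}
If $\deg V\leq D$, then the $\Gamma$-optimal subvarieties for $V$ have bounded degree.
\end{lem}

\begin{proof}
Let $W\neq V$ be $\Gamma$-optimal. For $W\subsetneq U\subset V$ we have $\langle U\rangle_\Gamma\subset\langle W\rangle_\Gamma+H_U$, and hence
\[0<\delta_\Gamma(U)-\delta_\Gamma(W)\leq\dg(U)-\dg(W).\]
So $W$ is a component of the intersection of $V$ with a translate of $H_W$. Its dimension is larger than expected inside the translate of $H_V$ that contains $V$. By Theorem 4.6 in \cite{Kir}, as $V$ varies in a family, all such components lie in translates of finitely many proper algebraic subgroups of $H_V$. Thus $W$ lies in a proper subvariety of $V$ of bounded degree, for which it is still optimal. We conclude by induction on $\dim V$.
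\end{proof}

\subsection{Specialization}

Choose a normal integral affine $\Q$-scheme $S$ of finite type, with function field contained in $K$, such that $A$ and its endomorphisms come from an abelian scheme over $S$. Let $\Omega\subset K$ be the algebraic closure of this function field. We call an abelian variety \emph{admissible} if it is a quotient of an abelian subvariety of a power of $A$. Admissible varieties and the homomorphisms between them extend over $S$; see Proposition I.2.7 in \cite{FC} and Section 2 of \cite{BD}. We equip each of them with a symmetric rigidified line bundle $L$ that is very ample over $S$, and we use product bundles on products.

By Noether normalization, $\cO(S)$ is finite over a polynomial ring $\Q[w]=\Q[w_1,\dots,w_e]$. We write $h$ for the absolute logarithmic height.

\begin{lem}\label{lem:spec}
There are finite sets $\Omega_C\subset\Omega$, for $C\geq1$, with the following property. For every finite set $E\subset\Omega$ there is a ring homomorphism $\sigma:\cO(S)[E]\to\Qb$ such that:
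\begin{enumerate}
\item each $\sigma(w_i)$ is an algebraic integer whose conjugates have modulus at most $3$;
\item if $y\in E$ and $\sigma(y)$ has height at most $C$ and degree at most $C$ over $\Q(\sigma(w))$, then $y\in\Omega_C$.
\end{enumerate}
\end{lem}

The proof combines Ekedahl's approach to Hilbert irreducibility \cite{Eke} with an approximation of one of Moriwaki's heights \cite{Mor}.

\begin{proof}
If $e=0$, take the identity and use Northcott's theorem. Let $e\geq1$, and choose a finite Galois extension of $\Q(w)$ with group $G$ that contains $\cO(S)[E]$. It defines a finite \'etale cover of a dense open subscheme $U\subset\mathbb{G}_{m,\Z}^e$. We shrink $U$ so that $E$ and a set of generators of $\cO(S)$ consist of regular functions on the cover, and distinct conjugates of an element of $E$ differ by units. By Chebotarev's theorem for schemes \cite{Ser}, each conjugacy class of $G$ is the Frobenius class of a point $r_p\in U(\mathbf{F}_p)$, with a different prime $p$ for each class.

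We will take $\sigma(w_i)=\omega_i=b_i^{1/N_i}$. Here the $N_i$ are distinct primes, different from these $p$, and the $b_i$ are integers with $2^{N_i}<b_i<3^{N_i}$ and $b_i\equiv r_{p,i}^{N_i}\bmod p$. Then (1) holds. The ring $\Z[\omega]=\Z[w]/(w_i^{N_i}-b_i)_i$ is \'etale over $\Z$ at $p$ and has the $\mathbf{F}_p$-point $r_p$. So $\omega$ is a point of $U$, and the decomposition group of a point above it meets every conjugacy class. This group is therefore $G$. Let $\sigma$ be evaluation at such a point. It maps the minimal polynomial of $y\in E$ over $\Q(w)$ to that of $\sigma(y)$ over $\Q(\omega)$.

Write a coefficient of one of these minimal polynomials as $f/g$ with coprime $f,g\in\Z[w]$, and put $P=f+w_0g$. For a polynomial over a number field, let $m(P)$ be the height defined by the Gauss norms at the finite places and, at the infinite places, by the Mahler measure on the torus $|w_0|=1$, $|w_i|=2$ $(i\geq1)$. Our $P$ is primitive, and its leading coefficient in $w_i$ shows that $m(P)\geq(\log2)\deg_{w_i}P$ for $i\geq1$. Hence a bound for $m(P)$ leaves only finitely many possibilities for $P$. It now suffices to arrange that $h(\sigma(f/g))\geq m(P)-1$ for each of the finitely many coefficients.

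We substitute $\omega_1,\dots,\omega_e$ in turn. At the $i$-th step we let $N_i\to\infty$ and take $b_i=2^{N_i}+O(1)$. We claim that the value of $m$ after the substitution tends to its value before. Regard $P$ as a polynomial in the remaining variables, with coefficients that are polynomials in $w_i$. These coefficients have no common zero since $f$ and $g$ are coprime, so they satisfy a B\'ezout identity. Consequently, the Gauss norm is unchanged outside a fixed finite set of places. We take $b_i$ and $N_i$ prime to these places. At each of them, the $N_i$ conjugates of $\omega_i$ are units with distinct reductions. So the Gauss norm changes for $O(1)$ conjugates only, and by a bounded factor. At an infinite place, the conjugates equidistribute on the circle of radius $2$, and the Mahler measure is continuous in the coefficients. This proves the claim.

Coprimality is preserved for large $N_i$, and after the last step $m$ equals $h(\sigma(f/g))$.
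\end{proof}

\subsection{Scales and directions}\label{sub:scales}

Fix a sequence $(\sigma_\nu)$ of homomorphisms as in Lemma \ref{lem:spec}, for increasing sets $E_\nu$ with union $\Omega$. It will be chosen in Section \ref{sec:pink}. Fix also a non-principal ultrafilter on the natural numbers, and let $\KK$ be the ultrapower of $\Qb$. The $\sigma_\nu$ embed $\Omega$ into $\KK$.

An \emph{internal} object is a sequence of objects modulo the ultrafilter, and theorems over $\Qb$ apply to it term by term. An admissible abelian variety gives the internal abelian variety formed by its fibers at the $\sigma_\nu$. A subvariety over $\KK$ is the same as an internal subvariety of finite degree. Numbers, polynomials and homomorphisms are ordinary ones unless we call them internal. We use \emph{saturation}: countably many internal conditions on countably many unknowns can be satisfied simultaneously if any finitely many of them can.

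For internal real numbers, $a=O(b)$ means that $|a|\leq Cb$ for some real $C$, and $a=o(b)$ means that this holds for all real $C>0$. Positive numbers $a,b$ have the same \emph{order} if $a=O(b)$ and $b=O(a)$. A \emph{scale} is an internal real number that is either $1$ or positive and infinite.

Let $k_0$ be the internal number field $(\Q(\sigma_\nu(w)))_\nu$. For a scale $s$ we put
\begin{gather*}
\KK_{\leq s}=\{y\in\KK: h(y)=O(s)\},\qquad \FF(s)=\{y\in\KK_{\leq s}:[k_0(y):k_0]=O(1)\},\\
\KK_{<s}=\{y\in\KK:h(y)=o(s)\}\ \text{ if $s$ is infinite},\qquad\KK_{<1}=\FF(1).
\end{gather*}
These are algebraically closed fields containing $\Omega$. The height of a subvariety is that of its Chow form. The \emph{locus} of a point $u$ over an algebraically closed field $F$ is the smallest subvariety defined over $F$ that contains $u$. If $u$ lies in an admissible variety and $F\supset\Omega$, then for every homomorphism $\varphi$,
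\begin{equation}\label{eq:dir}
\varphi\text{ vanishes on the direction of the locus}\iff\varphi(u)\text{ is $F$-rational}.
\end{equation}

We fix an abstract isomorphism $\KK\simeq\CC$, so that admissible varieties have complex Lie algebras with Hermitian forms. A \emph{real homomorphism} is an element of $\Hom(A',A'')\otimes\R$. Its rank, kernel and image refer to its action on Lie algebras, which is faithful. The orthogonal projectors onto the kernel and the image of $\varphi$ are real endomorphisms, being polynomials in $\varphi^\dagger\varphi$ and $\varphi\varphi^\dagger$, where $\dagger$ is the adjoint.

Let $\HH(A')$ be the internal vector space $A'(\KK)\otimes\R$ with the N\'eron-Tate norm $|\cdot|$. Real homomorphisms, also internal ones, act on these spaces, and $|\varphi(x)|=O(\|\varphi\||x|)$. Let $\widehat\HH(A')$ be the space of vectors of norm $O(1)$ modulo those of norm $o(1)$. We write $[x]$ for the class of $x$.

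\begin{defn}
The rank $\rk\xi$ of $\xi\in\widehat\HH(A')$ is the least rank of a real homomorphism $p:A''\to A'$, with $A''$ admissible, such that $\xi\in p(\widehat\HH(A''))$.
\end{defn}

The rank is subadditive, it is at most $\dim A'$, and real homomorphisms do not increase it.

\subsection{Metrized line bundles}

We use adelically metrized $\Q$-line bundles, written additively. Heights and intersection numbers are absolute, and $n_v$ is the weight of the place $v$. Symmetric line bundles on abelian varieties carry their canonical metrics, and $\cO(1)$ carries the Fubini-Study metric. For a family $f=(f_v)_{v\mid\infty}$ of functions, or for a constant, $\bar\cO[f]$ is the trivial bundle with $\|1\|_v=e^{-f_v}$ at the infinite places. For a non-zero section $F$ we put $h(F)=\sum_vn_v\log\sup\|F\|_v$.

A metrized bundle is \emph{nef} if it is semipositive and its height function is non-negative. Intersection numbers of nef bundles are non-negative. We need three known results. In the first two, $X$ is a projective variety of dimension $n$ over a number field $k$.

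\begin{itemize}
\item[(Z)] (Theorem 1.10 in \cite{Zha95}.) If $\bar M$ is nef, $M$ is ample and $\eta>0$, then the points of height at most $\bar M^{n+1}/M^n+\eta$ are Zariski dense in $X$.
\item[(Y)] (Theorem 2.2 in \cite{Yua}, Theorem 5.2.2 in \cite{YZ}.) If $\bar P,\bar Q$ are nef and $\bar P^{n+1}>(n+1)\bar P^n\bar Q$, then some positive multiple of $\bar P-\bar Q$ has a non-zero section over $k$ of supremum norm at most $1$ at every place.
\item[(P)] (Faltings' product theorem, in the form of the Corollary in \cite{Eve}.) Let $\ell\geq2$, $n_1,\dots,n_\ell\geq1$ and $\eta>0$. There is a constant $C$ as follows. Let $R\neq0$ be a multihomogeneous polynomial on $\prod\PP^{n_i}$ over a number field $k$, with degrees $d_i$ satisfying $d_i/d_{i+1}\geq C$. If $R$ has index at least $\eta$ at $(x_1,\dots,x_\ell)$, then some $x_i$ lies on a proper subvariety of $\PP^{n_i}$ of degree at most $C$ and height at most $C(d_1+\dots+d_\ell+h(R))/d_i$, defined over an extension of $k$ of degree at most $C$.
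\end{itemize}
Here the index is the minimum of $\sum|T_i|/d_i$ over the multi-indices $(T_1,\dots,T_\ell)$ of the non-zero Taylor coefficients.

The next lemma says that the metrics on our varying fibers behave as on a fixed variety. Places of $\Q$ are denoted by $p$, and balls refer to the projective distance.

\begin{lem}\label{lem:metric}
Let $M$ be a symmetric line bundle on the abelian scheme attached to an admissible variety $A'$. There is a finite set $\mathcal P$ of places of $\Q$ such that the following hold on the fibers at all $\sigma_\nu$ and at all places $v\mid p$.
\begin{enumerate}
\item If $M$ is very ample, its canonical metric agrees with the metric given by fixed generating sections up to a bounded factor. The factor is $1$ if $p\notin\mathcal P$.
\item For every $\eta>0$ there is $0<\theta\leq1$ such that, for $p\in\mathcal P$, the bundle $M$ has on each open ball of radius $\theta$ a nowhere vanishing section whose logarithmic norm varies by at most $\eta$. For $p\notin\mathcal P$, it has a section of constant non-zero norm on each open ball of radius $1$.
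\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lem:spec}(1), for each $f\in\cO(S)$ the numbers $|\sigma_\nu(f)|_v$ are bounded, and they are at most $1$ outside a finite set of $p$. Every $M$ is a difference of very ample bundles, so we may assume that $M$ is very ample. For the metric given by generating sections, (2) is seen by choosing a section that is largest at the center of the ball. The logarithm of the ratio of the two metrics is Tate's series $\sum_{j\geq0}4^{-j-1}g\circ[2^j]$, where $g$ compares the two metrics on $[2]^*M\simeq4M$ given by generating sections. Now $g$ and $[2]$ are described by polynomials and Nullstellensatz identities with coefficients in $\cO(S)$. So $g$ is bounded, $g$ and $[2]$ are uniformly continuous, uniformly in $\nu$ and $v\mid p$, and $g=0$ for almost all $p$. Both assertions follow.
\end{proof}

\subsection{A consequence of Ax's theorem}

The following lemma is a variant of arguments in \cite{Rem09} and \cite{OAI1}. By a \emph{product subgroup} of $\prod A_i$ we mean a product of abelian subvarieties of the factors.

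\begin{lem}\label{lem:ax}
Let $Y=\prod_{i=1}^\ell Y_i\subset\bA=\prod_{i=1}^\ell A_i$ be a product of subvarieties of complex abelian varieties, and let $\fk\subset\Lie\bA$ be a complex subspace. Suppose that $T_yY\cap\fk\neq0$ at every smooth point $y$. Then there is a product subgroup $B\neq0$ with $\Lie B\subset T_yY+\fk$ for general $y\in Y$.
\end{lem}

\begin{proof}
Let $U$ be the open set of smooth points at which $\dim(T_yY\cap\fk)$ takes its least value $f\geq1$. The torus $(\CC^\times)^\ell$ acts on $\Lie\bA$ and preserves each $T_yY$. For $a$ in this torus we thus have $\dim(T_yY\cap a\fk)=f$ on $U$. By the constant rank theorem, through each $y\in U$ passes a germ of an $f$-dimensional submanifold of $Y$ that lies in $y+\exp(a\fk)$. Let $Z$ be its Zariski closure and $B=H_Z\neq0$. Ax's theorem \cite{Ax} gives
\[\dim Z+\dim(a\fk\cap\Lie B)\geq\dim B+f.\]
We have $\dim Z\leq\dim(T_yY\cap\Lie B)$, and the subspaces $T_yY\cap\Lie B$ and $a\fk\cap\Lie B$ meet in dimension at most $f$. So they span $\Lie B$, and $a^{-1}\Lie B\subset T_yY+\fk$.

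For fixed $B$ this is a Zariski closed condition on $(y,a)\in U\times(\CC^\times)^\ell$. As there are only countably many $B$, one of them satisfies it for all $(y,a)$. The spaces $a^{-1}\Lie B$ span the Lie algebra of the product of the projections of $B$.
\end{proof}

\section{A Vojta inequality with several scales}\label{sec:vojta}

Let $s_1,\dots,s_\ell$ be scales with $\ell\geq2$ and $s_i=o(s_{i+1})$. For each $i$, let $A_i$ be admissible and let
\[z_i=(u_i,t_i)\in(A_i\times\PP^{m_i})(\KK),\qquad|u_i|^2=O(s_i),\quad h(t_i)=o(s_i).\]
Let $X_i$ be the locus of $z_i$ over $\FF_i=\FF(s_i/s_1)$, and suppose that $n_i=\dim X_i\geq1$. If $s_1=1$, we assume that $m_1=0$. If $s_1$ is infinite, we assume that $|u_1|^2$ has the order of $s_1$. Put
\[\bA=\prod A_i,\quad X=\prod X_i,\quad n=\dim X,\quad z=(z_i)_i,\quad\xi=\bigl[(u_i/\sqrt{s_i})_i\bigr]\in\widehat\HH(\bA).\]
Let $\cO_i$ be the bundle $\cO(1)$ on $\PP^{m_i}$. A real endomorphism $\varphi$ of $\bA$ defines real classes on $X$ and on $X^m$:
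\[M_\varphi=\varphi^*L+\sum_i\cO_i,\qquad M_\varphi^\Delta=\sum_{l=1}^{m-1}\bigl(\varphi\circ(\mathrm{pr}_l-\mathrm{pr}_{l+1})\bigr)^*L+\sum_{l=1}^m\sum_i\mathrm{pr}_l^*\cO_i.\]

\begin{prop}\label{prop:vojta}
Let $\varphi_0\in\End(\bA)\otimes\R$ be an orthogonal projector. Suppose that $(M_{\varphi_0})^n>0$ on $X$, and that $(M_{\varphi_0}^\Delta)^{mn}>0$ on $X^m$ for some $m\geq2$. Then $\varphi_0(\xi)\neq0$.
\end{prop}

We begin with some notation. Let $k$ be a totally imaginary internal number field of finite degree over $k_0$ over which all the varieties are defined. Choose positive internal rational numbers $a_i$ with $a_1=1$ and $a_i^2s_i/s_1=1+o(1)$. Put $a=\mathrm{diag}(a_i)$ and $\Lambda=\prod a_i^{2n_i}$.

We let $\varphi$ range over the invertible elements of $\End(\bA)\otimes\Q$ that are close to $\varphi_0$. Then $\|\varphi\|^2<2$, and the two intersection numbers in the proposition stay above a positive constant. With $H_i=L+\cO_i$ on $A_i\times\PP^{m_i}$, we set
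\[\bar\cM=(\varphi a)^*\bar L+\sum a_i^2\bar\cO_i,\qquad\bar\cH=\sum a_i^2\bar H_i.\]
Both $\bar\cM$ and $2\bar\cH-\bar\cM$ are nef, $\cM$ is ample, and
\begin{equation}\label{eq:hz}
h_{\bar\cM}(z)=s_1\bigl(|\varphi(\xi)|^2+o(1)\bigr).
\end{equation}
On $X$ we have
\begin{equation}\label{eq:hom}
\cM^n=\Lambda M_\varphi^n,\quad\cM^{n-1}H_1=\Lambda M_\varphi^{n-1}H_1,\quad\cH^n=O(\Lambda),\quad\bar\cH^{n+1}=O(\Lambda).
\end{equation}
Indeed, scaling the $i$-th summand of a tangent space of $X$ by $a_i$ multiplies the determinant of any Hermitian form by $\Lambda$, which gives the first three relations. For the last, expanding gives $\bar\cH^{n+1}=O\bigl(\Lambda\sum a_i^2(\bar H_i^{n_i+1}\cdot X_i)\bigr)$. Here $\bar H_i^{n_i+1}\cdot X_i=O(a_i^{-2})$ by Lemma \ref{lem:metric}(1), because $X_i$ is defined over $\FF_i$.

Call a nef bundle $\bar E$ \emph{dominated} if $C(\bar\cH+\bar\cO[1])-\bar E$ is nef for some constant $C$. By \eqref{eq:hom}, all intersection numbers of dominated bundles are $O(\Lambda)$. The same remarks apply on $X^m$, with $\Lambda^m$ in place of $\Lambda$.

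\begin{lem}\label{lem:liouville}
Let $\epsilon\geq0$ be rational and $\bar\cN=\bar\cM-\epsilon\bar H_1$. Let $N$ be a positive internal integer, and let $F$ be a non-zero internal section of $N\cN$ on $X$, defined over $k$, with $h(F)\leq O(N)$. Then
\[h_{\bar\cN}(z)\geq-h(F)/N-o(s_1).\]
\end{lem}

\begin{proof}
Replacing $F$ by a power, we may assume that $N$ is as divisible as we like. Embed $X_i$ by $H_i$. After a rational change of coordinates, the first $n_i+1$ coordinates define a finite map $\rho_i:X_i\to\PP^{n_i}$. The point $\rho_i(z_i)$ is generic over $\FF_i$. So it lies in the standard affine chart, and $\rho_i$ is \'etale over a neighborhood of it. The affine coordinates centered at $\rho_i(z_i)$ give local parameters $\tau_i$ at $z_i$. Let $\delta$ be the degree of $\rho=\prod\rho_i$, and put $d_i=2\delta Na_i^2$.

\emph{The index of $F$ at $z$ is $o(1)$.} We have
\[2\bar\cH-\bar\cN=a^*(2\bar L-\varphi^*\bar L)+\sum a_i^2\bar\cO_i+\epsilon\bar H_1.\]
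By pulling back fixed generating sections, we find a section $G$ of $N(2\cH-\cN)$ over $k$ with $G(z)\neq0$ and $h(G)\leq O(N)$. The norm of $FG$ under $\rho$ is a non-zero polynomial $R$ over $k$ of multidegree $(d_i)$. Its index at $\rho(z)$ is at least the index of $F$ at $z$.

Each homogeneous coordinate on $X_i$ satisfies a monic homogeneous equation over the first $n_i+1$ coordinates, with coefficients in $\FF_i$. Hence the logarithmic distances between the metrics of $\bar H_i$ and $\rho_i^*\bar\cO(1)$ have weighted sum $O(a_i^{-2})$ over all places. A general value of $R$ is a product of $\delta$ values of $FG$, so
\[h(R)\leq\delta\,h(FG)+O\Bigl(\sum d_ia_i^{-2}\Bigr)\leq O(N).\]
The ratios $d_i/d_{i+1}$ are infinite. If the index were not $o(1)$, then (P) would put some $\rho_i(z_i)$ on a proper subvariety of finite degree and of height $O(N/d_i)=O(s_i/s_1)$, defined over an extension of $k_0$ of finite degree. This subvariety would be defined over $\FF_i$, which is impossible.

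Choose a multi-index $(T_i)$ that attains the index. Then $|T_i|=o(Ns_1/s_i)$. The corresponding Taylor coefficient of $F$ defines a non-zero algebraic vector $F_T$ in the fiber of $N\cN$ at $z$, independently of the local trivialization.

\emph{Cauchy's inequality.} Let $y$ be an affine coordinate on $X_i$, centered at $z_i$. Since $z_i$ is generic, $y$ is a simple root of its minimal equation at $z_i$. We can write this equation as
\[y=\sum c_{\alpha j}\tau_i^\alpha y^j,\qquad c_{\alpha j}\in\KK_{\leq s_i},\]
where the sum is finite and each term has $\alpha\neq0$ or $j\geq2$. Let $R_{i,v}$ be the maximum of $1$ and of all $|c_{\alpha j}|_v$, for all coordinates $y$, multiplied by a large constant if $v\mid\infty$. Then $\sum n_v\log R_{i,v}=O(s_i)$. For $0<\theta_v\leq1$, iteration of these equations gives an analytic inverse of $\rho_i$ on the open polydisc of radius $\theta_vR_{i,v}^{-2}$. Its image lies in the open ball of radius $\theta_v$ about $z_i$.

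The bundle $\bar\cN$ is a combination, with coefficients $O(1)$, of finitely many fixed symmetric bundles and of the $\bar\cO_i$. Fix a real $\eta>0$ and apply Lemma \ref{lem:metric}(2), which also holds for the $\bar\cO_i$. Take $\theta_v=\theta$ above $\mathcal P$ and $\theta_v=1$ elsewhere. On the product of the polydiscs, we obtain a trivialization of $N\cN$ whose logarithmic norm varies by $O(\eta N)$ above $\mathcal P$ and is constant elsewhere. Cauchy's inequality now gives
\[-Nh_{\bar\cN}(z)=\sum_vn_v\log\|F_T\|_v\leq h(F)+O(\eta N)+\sum_i|T_i|\,O_\eta(s_i).\]
The last sum is $o(Ns_1)$, and $\eta$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vojta}]
Suppose that $\varphi_0(\xi)=0$. Then $|\varphi(\xi)|\to0$ as $\varphi\to\varphi_0$.

\emph{Case 1: $s_1$ is infinite.} Fix a rational $\epsilon>0$ with $M_\varphi^n>n\epsilon M_\varphi^{n-1}H_1$ for all $\varphi$ near $\varphi_0$. For $\bar P=\bar\cM+\bar\cO[C]$ and $\bar Q=\epsilon\bar H_1$, we get from \eqref{eq:hom} that
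\[\bar P^{n+1}-(n+1)\bar P^n\bar Q=(n+1)C\Lambda\,(M_\varphi^n-n\epsilon M_\varphi^{n-1}H_1)+O(\Lambda).\]
This is positive for a large real $C$. So (Y) provides a section $F$ of a multiple $N(\cM-\epsilon H_1)$ with $h(F)\leq CN$. Lemma \ref{lem:liouville} and \eqref{eq:hz} yield $\epsilon|u_1|^2/s_1\leq|\varphi(\xi)|^2+o(1)$. This is false for $\varphi$ close to $\varphi_0$.

\emph{Case 2: $s_1=1$.} For $0<b<\bar\cM^{n+1}/((n+1)\cM^n)$, we apply (Y) to $\bar\cM$ and $\bar\cO[b]$ and obtain a section with $h(F)\leq-bN$. Lemma \ref{lem:liouville} gives $b\leq|\varphi(\xi)|^2+o(1)$. Hence, by (Z), for every real $\eta>0$ we can choose $\varphi$ so that the points with $h_{\bar\cM}\leq\eta$ are internally Zariski dense in $X$. All constants below are independent of $\eta$ and $\varphi$.

On $X^m$, consider $\bar\cS_1=\sum_l\mathrm{pr}_l^*\bar\cM$ and the bundle $\bar\cS_2$ obtained from $M_\varphi^\Delta$ by replacing $\varphi$ with $\varphi a$ and $\cO_i$ with $a_i^2\cO_i$. Both are dominated, and their degrees have the order of $\Lambda^m$. There is a dense set of points of $X^m$ on which both heights are $O(\eta)$. For $v\mid\infty$, let $\mu_{1,v}$ and $\mu_{2,v}$ be the probability measures given by the top powers of their curvature forms.

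We first show that these measures are close. Let $f=(f_v)$ be an internal family of smooth functions on the $m$-th power of the projective space containing $A_1$, taken from a fixed finite set. Put $I_j=\sum_{v\mid\infty}n_v\int f_v\,d\mu_{j,v}$ and $\bar E_j=\bar\cO[f-I_j]$, so that $\bar\cS_j^{mn}\bar E_j=0$. Let $\bar B$ be a large multiple of the sum of $\bar\cO[1]$ and the canonical bundle $\bar L$ of $A_1^m$. The complex fibers of $A_1$ lie over a compact subset of $S(\CC)$, so we can choose this multiple such that $\bar B\pm\bar E_j$ is nef. For a small rational $t>0$, take
\[\bar P=\bar\cS_j+t(\bar B\pm\bar E_j)+\bar\cO[Ct^2],\qquad\bar Q=t\bar B.\]
The terms linear in $t$ cancel, and
\[\bar P^{mn+1}-(mn+1)\bar P^{mn}\bar Q=\bar\cS_j^{mn+1}+O(t^2\Lambda^m)+(mn+1)Ct^2\bigl(\cS_j^{mn}+O(t\Lambda^m)\bigr).\]
This is positive if $C$ is large and $t$ is small. By (Y), we have $h_{\bar\cS_j}\pm t(h_{\bar\cO[f]}-I_j)+Ct^2\geq0$ outside a proper closed subset. Evaluating these four inequalities at one point of our dense set, we find that
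\begin{equation}\label{eq:close}
|I_1-I_2|=O(t+\eta/t).
\end{equation}

We now choose $f$ so as to violate \eqref{eq:close}. Let $\lambda_v$ be the probability measure on $X_{1,v}(\CC)$ defined by $\bar L$. The image of $\mu_{1,v}$ on $X_{1,v}(\CC)^m$ is a product measure $\mu_v^{\otimes m}$, and $\mu_v\leq C_1\lambda_v$ for a constant $C_1\geq1$. The eigenvalues of the curvature form of $\bar\cS_2$, relative to that of $\sum\mathrm{pr}_l^*\bar\cH$, are at most $8$. On vectors $(v_1,\dots,v_m)$ tangent to $X_1^m$, this form is at most $2\sum|v_l-v_{l+1}|^2$. So its least eigenvalue is small wherever the $m$ tangent spaces of $X_1$ are close to each other in $\Lie A_1$. Hence there is $\beta>0$ such that the image of $\mu_{2,v}$ is at most $4^{-m}\lambda_v^{\otimes m}$ on the set of tuples of smooth points whose tangent spaces make angles less than $\beta$.

Since $X_1$ is defined over $\FF(1)$, it is the fiber of a flat family with geometrically integral fibers, over an affine $S$-scheme $T$ of finite type, at a point of height $O(1)$. We may assume that $k$ was chosen so that this point is $k$-rational. The height bound shows that at least half of its complex conjugates lie in a fixed compact subset of $T(\CC)$. So there is $b_0\in T(\CC)$ such that every neighborhood of $b_0$ contains a proportion of the conjugates that is not $o(1)$.

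Choose smooth non-negative functions $g_1,\dots,g_J$ on projective space, with $\sum g_j\leq1$, that have the following properties on the fiber over $b_0$. Their supports avoid the singular locus, the tangent spaces on each support make angles less than $\beta$, and $\int\sum g_j\,d\lambda>1-1/(2C_1)$. These properties persist on nearby fibers. They therefore hold for $X_{1,v}$ for all $v$ in a set of infinite places whose weight is at least some real $\kappa>0$.

For such $v$ we have $\sum_j\mu_v(g_j)\geq1/2$, so some $j$ satisfies $\mu_v(g_j)\geq\frac14(\lambda_v(g_j)+1/J)$. Take $f_v=g_j^{\otimes m}$. Then
\[\int f_v\,d\mu_{1,v}-\int f_v\,d\mu_{2,v}\geq\mu_v(g_j)^m-4^{-m}\lambda_v(g_j)^m\geq(4J)^{-m}.\]
With $f_v=0$ at the other places, we get $I_1-I_2\geq\kappa(4J)^{-m}$. This contradicts \eqref{eq:close} if we first choose $t$ and then $\eta$ small enough.
\end{proof}

\section{A lower bound for the rank}\label{sec:rank}

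\begin{thm}\label{thm:rank}
Let $s_1,\dots,s_\ell$ be scales with $s_i=o(s_{i+1})$. Let $A_i$ be admissible, let $u_i\in A_i(\KK_{\leq s_i})$, and let $Y_i$ be the locus of $u_i$ over $\KK_{<s_i}$. Then $\xi=[(u_i/\sqrt{s_i})_i]$ satisfies
\[\rk\xi\geq\sum_i\dg(Y_i).\]
\end{thm}

\begin{proof}
We induct on the dimension of $\bA=\prod A_i$. After applying homomorphisms $A_i\to H_{Y_i}$ that restrict to isogenies on $H_{Y_i}$, we may assume that each $Y_i$ is transverse. We discard the factors with $A_i=0$, and we may assume that some factor remains. Let $p$ be a real homomorphism of rank $\rk\xi$ with $\xi$ in its image, and let $\fk\subset\Lie\bA$ be the image of $p$. The orthogonal projector $\varphi_0$ with kernel $\fk$ satisfies $\varphi_0(\xi)=0$.

Let $Y_i'$ be the locus of $u_i$ over the algebraic closure of the compositum of $\KK_{<s_i}$ and $\FF_i=\FF(s_i/s_1)$. Then $Y_1'=Y_1$. Put $Y'=\prod Y_i'$, and let $B$ be the largest product subgroup with $\Lie B\subset T_yY'+\fk$ for general $y\in Y'$.

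We claim that $B\neq0$. Suppose otherwise. Choose finite tuples $t_i$ in $\KK_{<s_i}$ such that $Y_i'$ is defined over the algebraic closure of $\FF_i(t_i)$, with $t_1$ empty if $s_1=1$. When $s_i$ is infinite, we include in $t_i$ an internal root of unity of infinite degree over $k_0$. If $\ell=1$, we add a second factor with $A_2=0$, a larger scale, and such a root of unity as $t_2$. As $u_1$ is not $\KK_{<s_1}$-rational, we are now in the situation of Section \ref{sec:vojta}. By generic smoothness, for $y$ in a dense open set $U\subset Y'$, the point $(y,t)$ is smooth on $X$ and
\[T_{(y,t)}X\cap(\Lie\bA\times0)=T_yY'.\]
We shrink $U$ so that $\dim(T_yY'+\fk)$ is constant on it, and we put $\mathfrak c=\bigcap_{y\in U}(T_yY'+\fk)$. Then $\mathfrak c\supset\fk$ and $T_yY'+\mathfrak c=T_yY'+\fk$ on $U$. Since $B=0$, Lemma \ref{lem:ax} shows that $T_yY'\cap\mathfrak c=0$ for general $y$. It follows that $\mathfrak c=\fk$ and that $T_yY'\cap\fk=0$ on $U$.

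The semipositive form representing $M_{\varphi_0}$ is therefore definite at $(y,t)$, and $(M_{\varphi_0})^n>0$. Next, choose $y_1,\dots,y_m\in U$ with $m\geq2$ and $\bigcap_l(T_{y_l}Y'+\fk)=\fk$. A null vector of the form representing $M^\Delta_{\varphi_0}$ at $((y_l,t))_l$ consists of vectors $v_l\in T_{y_l}Y'$ that are all congruent modulo $\fk$. They lie in $\fk$ and hence vanish. So $(M^\Delta_{\varphi_0})^{mn}>0$. This contradicts Proposition \ref{prop:vojta} and proves the claim.

Let $\pi=\prod\pi_i$ be the quotient by $B$. By Lemma \ref{lem:ax} and the maximality of $B$, we have $\pi(T_yY')\cap\pi(\fk)=0$ for general $y$. Hence $\Lie B$ is the sum of $T_yY'\cap\Lie B$ and $\fk\cap\Lie B$. Moreover,
\[\dim(T_yY'\cap\Lie B)=\sum(\dim Y_i'-\dim\pi_iY_i')\leq\sum(\dim Y_i-\dim\pi_iY_i),\]
because the transcendence degree of $u_i$ over $F(\pi_iu_i)$ can only drop when the field $F$ grows. Therefore
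\[\dim(\fk\cap\Lie B)\geq\sum(\codim Y_i-\codim\pi_iY_i).\]
The inductive hypothesis gives $\dim\pi(\fk)\geq\rk\pi(\xi)\geq\sum\codim\pi_iY_i$. We add these two inequalities.
\end{proof}

\section{Proof of Theorem \ref{thm:pink}}\label{sec:pink}

We regard $A$ as embedded in projective space by $L$.

\begin{prop}\label{prop:cover}
There are $c$ and $\varepsilon>0$, depending only on $A$ and $D$, with the following property. If $V\subset A$ is transverse of degree at most $D$ and $\Gamma$ has rank $r$, then $V(K)\cap(\Gamma+A^{[\dim V+1]}+A_\varepsilon)$ is covered by at most $c^{1+r}$ hypersurfaces of degree at most $c$ that do not contain $V$.
\end{prop}

Theorem \ref{thm:pink} follows by induction on $\dim V$. If $V$ is not transverse, one coset suffices. Otherwise we pass to the components of the hypersurface sections, which have bounded degree. The rest of this section is the proof of the proposition.

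\subsection{Passing to the limit}

Suppose that for every $\nu\geq1$ there is a counterexample $(V_\nu,\Gamma_\nu,r_\nu)$ with $c=\nu$ and $\varepsilon=1/\nu$. A subset of $V_\nu$ lies on a hypersurface of degree at most $\nu$ not containing $V_\nu$ if and only if it imposes fewer conditions on forms of degree $\nu$ than $V_\nu$ does. This can be tested on finite subsets. By Tychonoff's theorem, some finite subset $\Sigma_\nu$ of the intersection already fails to be covered by $\nu^{1+r_\nu}$ such hypersurfaces. For each $x\in\Sigma_\nu$, choose $\gamma_x\in\Gamma_\nu$, $z_x\in A_{1/\nu}$ and $\beta_x\in\End(A)$ with
\begin{equation}\label{eq:rel}
\beta_x(x-\gamma_x-z_x)=0,\qquad\dim\ker\beta_x<\codim V_\nu.
\end{equation}

A general specialization of these finitely many data preserves the irreducibility, dimension, degree and transversality of $V_\nu$. It also preserves the numbers of conditions imposed by $V_\nu$ and by the subsets of $\Sigma_\nu$, as well as \eqref{eq:rel}. The $\gamma_x$ continue to generate a group of rank at most $r_\nu$. So we may assume that the data are defined over $\Omega$. We then specialize them to $\Qb$ by a homomorphism $\sigma_\nu$ from Lemma \ref{lem:spec}. We take $E_\nu$ large enough for the specialization to be general. We also put into $E_\nu$ the ratios of the coordinates of $\varphi(x-x')$, for all $x,x'\in\Sigma_\nu$ and the first $\nu$ endomorphisms $\varphi$ of $A$. If $K=\Qb$, no specialization takes place.

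Now form the ultraproduct as in Section \ref{sub:scales}. We obtain a transverse subvariety $V\subset A_\KK$, an internal group $\Gamma$ of rank at most $r=(r_\nu)$, and an internal set $\Sigma\subset V(\KK)$ whose points satisfy \eqref{eq:rel} with $|z_x|=o(1)$. By Lemma \ref{lem:spec}(2), for $x,x'\in\Sigma$ and $\varphi\in\End(A)$,
\begin{equation}\label{eq:north}
\varphi(x-x')\in A(\FF(1))\implies\varphi(x-x')\in A(\Omega).
\end{equation}

Call an internal subset of $\Sigma$ \emph{large} if, for every real $c$, it is not covered by an internal family of at most $c^{1+r}$ hypersurfaces of degree at most $c$ that do not contain $V$. The set $\Sigma$ is large, and large sets are Zariski dense in $V$. If a large set is internally divided into at most $C^{1+r}$ parts with $C$ real, then one part is large. Indeed, otherwise the least integers $c$ that work for the various parts would form an internal set of finite numbers, and such a set has a finite maximum.

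\subsection{Centering}

Call an abelian subvariety $B\subset A$ \emph{essential} if the image of $V$ under $\pi_B:A\to A/B$ has finite stabilizer. For each essential $B$, choose $a_B\in(A/B)(\KK)$ such that the height of $Z_B=\pi_B(V)-a_B$ is within $1$ of the infimum of the heights of all translates of $\pi_B(V)$. For $x\in V(\KK)$ put
\[u_B(x)=\pi_B(x)-a_B\in Z_B,\qquad s_B(x)=\max\{1,|u_B(x)|^2\}.\]
For every infinite scale $s$ we then have
\begin{equation}\label{eq:center}
\pi_B(V-x)\text{ is defined over }\KK_{<s}\implies s_B(x)=o(s).
\end{equation}
Indeed, the hypothesis and the choice of $a_B$ imply that both $Z_B-u_B(x)$ and $Z_B$ are defined over $\KK_{<s}$. Only finitely many translations carry one to the other, so $u_B(x)$ is $\KK_{<s}$-rational.

\subsection{The covering argument}

Let $\bB=(B_1,\dots,B_l)$ be a tuple of essential subvarieties. Put $A_\bB=\prod A/B_i$ and
\[\xi_\bB(x)=\bigl(u_{B_i}(x)/\sqrt{s_{B_i}(x)}\bigr)_i\in\HH(A_\bB).\]
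Let $\Gamma_\bB\subset\HH(A_\bB)$ be the internal subspace spanned by the images, under $\Hom(A,A_\bB)$, of $\Gamma$ and of lifts to $A$ of the $a_{B_i}$. It has dimension $O(1+r)$ and is stable under real endomorphisms.

For $x\in\Sigma$, consider the internal real homomorphism $p_x=(s_{B_i}(x)^{-1/2}\pi_{B_i})_i$, which has norm $O(1)$. Let $q_x$ be the orthogonal projector onto $p_x(\Lie\ker\beta_x)$. By \eqref{eq:rel}, the vector $x-\gamma_x-z_x$ is fixed by the projector onto $\Lie\ker\beta_x$, so it is killed by $(1-q_x)p_x$. Hence
\[(1-q_x)\xi_\bB(x)=\gamma_\bB(x)+(1-q_x)p_x(z_x)\quad\text{with }\gamma_\bB(x)\in\Gamma_\bB.\]
The last term has norm $o(1)$, and $|\gamma_\bB(x)|$ is bounded by a constant depending only on $\bB$. The projector $q_x$ is infinitely close to an ordinary real projector of the same rank. Therefore
\begin{equation}\label{eq:upper}
\rk\bigl([\xi_\bB(x)]-[\gamma_\bB(x)]\bigr)\leq\codim V-1.
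\end{equation}

A ball of radius $R$ in Euclidean $d$-space is covered by $(1+2R/\eta)^d$ balls of radius $\eta$. So for each $\bB$ and each real $\eta>0$, every large set has a large subset on which $\gamma_\bB$ varies by at most $2\eta$. There are only countably many $\bB$. We thus find large sets $\Sigma^{(1)}\supset\Sigma^{(2)}\supset\cdots$ such that every $[\gamma_\bB]$ is constant on their intersection $\Sigma^{(\infty)}$.

\subsection{An indiscernible sequence}

Let $F_0\subset\KK$ be a countable algebraically closed field containing $\Omega$ over which $V$ and all $a_B$ are defined. Consider the maps
\[P(x_1,\dots,x_m)=\varphi\bigl(u_B(x_1),\dots,u_B(x_m)\bigr),\]
where $B$ is essential and $\varphi\in\Hom((A/B)^m,A/B)$. For such maps $P,P'$ and rational $q>0$, consider the internal conditions
\[\max\{1,|P|^2\}\leq q\max\{1,|P'|^2\}\qquad\text{and}\qquad[k_0(P):k_0]\leq q.\]
There are countably many of them. We claim that there is a sequence $(x_j)_{j\in\Z}$ in $\Sigma^{(\infty)}$ such that:
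\begin{itemize}
\item[(a)] the $x_j$ are independent generic points of $V$ over $F_0$;
\item[(b)] each condition has the same truth value on all $(x_{j_1},\dots,x_{j_m})$ with $j_1<\dots<j_m$.
\end{itemize}
Indeed, by density and saturation, each $\Sigma^{(i)}$ contains an infinite sequence satisfying (a). By Ramsey's theorem, a subsequence satisfies (b) for any given finite set of conditions. The claim follows by saturation. By (a), every infinite subsequence is Zariski dense in $V$.

For $M\geq1$ we put $J=\{2,4,\dots,2M\}$.

\begin{lem}\label{lem:step}
Let $B\neq A$ be essential, and write $u_j=u_B(x_j)$ and $s_j=s_B(x_j)$. There is an essential $B^+\supsetneq B$ such that either $B^+=A$ or $s_{B^+}(x_j)=o(s_j)$ for all $j$, and such that one of the following holds with $\kappa=\codim Z_B-\codim Z_{B^+}$.
\begin{enumerate}
\item The $s_j$ are infinite and have pairwise different orders. For every $j$, the locus of $u_j$ over $\KK_{<s_j}$ has geodesic defect at least $\kappa$.
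\item All $s_j$ have the order of one scale $s$. The locus of $(u_j)_{j\in J}$ over $\KK_{<s}$ has geodesic defect at least $M\kappa-C$, where $C$ is independent of $M$.
\end{enumerate}
\end{lem}

\begin{proof}
By (b), the orders of the $s_j$ are strictly monotone or constant. In each case we will define an abelian subvariety $B'\subset A/B$, with quotient map $\psi$. We then obtain $A/B^+$ by dividing $(A/B)/B'$ by the neutral component of the stabilizer of $\psi(Z_B)$. Thus $B^+$ is essential and $\codim Z_{B^+}=\codim\psi(Z_B)$. Setting $f=\dim Z_B-\dim\psi(Z_B)$, we have $\kappa=\dim B'-f$. The strict inclusion $B\subsetneq B^+$ will follow from the other assertions.

Suppose that the orders are strictly monotone. As the sequence is indexed by $\Z$, every $s_j$ is infinite, and infinitely many $u_{j'}$ are $\KK_{<s_j}$-rational. These are dense in $Z_B$, so $Z_B$ is defined over $\KK_{<s_j}$. Let $Y$ be the locus of $u_j$ over this field and let $B'=H_Y$. By \eqref{eq:dir} and (b), $B'$ is independent of $j$. The variety $Y$ lies in the fiber of $\psi|_{Z_B}$ through $u_j$, which has dimension $f$ by (a). Hence $\dg(Y)\geq\kappa$. Moreover $\psi(Z_B-u_j)$ is defined over $\KK_{<s_j}$, and so is its image $\pi_{B^+}(V-x_j)$. Now \eqref{eq:center} gives $s_{B^+}(x_j)=o(s_j)$.

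Suppose next that all $s_j$ have the order of the scale $s$. By (b), whether a point $P(x_{j_1},\dots,x_{j_m})$ is $\KK_{<s}$-rational does not depend on $j_1<\dots<j_m$. In particular, the direction $B'$ of the locus of $u_j-u_{j'}$ over $\KK_{<s}$ is the same for all $j\neq j'$.

If $s$ is infinite, then $\psi(Z_B-u_j)$ contains the dense set of $\KK_{<s}$-rational points $\psi(u_{j'}-u_j)$. Again \eqref{eq:center} gives $s_{B^+}(x_j)=o(s)$. If $s=1$, then \eqref{eq:north} shows that $\psi(u_j-u_{j'})$ is $\Omega$-rational, since the target of $\psi$ maps to $A$ with finite kernel. By (a), $\psi\pi_B(V-V)$ is then a point. As $V$ is transverse, we get $B'=A/B$ and $B^+=A$.

It remains to bound the defect of the locus $Y$ of $(u_j)_{j\in J}$. Let $(\varphi_j)_{j\in J}:(A/B)^J\to A/B$ be a homomorphism that vanishes on $H_Y$. Then $\sum\varphi_j(u_j)$ is $\KK_{<s}$-rational. This remains true if we replace a single $u_j$ by $u_{j+1}$, because $J$ consists of even numbers. So $\varphi_j(u_j-u_{j+1})$ is $\KK_{<s}$-rational, and $\varphi_j$ vanishes on $B'$. It follows that $H_Y\supset(B')^J$, and hence
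\[\dim H_Y=M\dim B'+\dim\psi^J(H_Y)\geq M\dim B'+\dim\psi^J(Y).\]
On the other hand, $Z_B$ is defined over a field $F_1\subset F_0$ of finite transcendence degree $C$ over $\Omega$. Each $u_j$ has transcendence degree $f$ over $F_1(\psi(u_j))$. Therefore $\dim Y\leq\dim\psi^J(Y)+C+Mf$, and $\dg(Y)\geq M\kappa-C$.
\end{proof}

\subsection{Conclusion}

Let $B_1$ be the neutral component of the stabilizer of $V$. It is essential, and $\codim Z_{B_1}=\codim V$, which is positive by \eqref{eq:rel}. Define $B_{i+1}=B_i^+$ until $B_{l+1}=A$, and let $\bB=(B_1,\dots,B_l)$. This tuple does not depend on $M$, and the corresponding numbers $\kappa$ add up to $\codim V$.

If $B_i$ is in case (1) of Lemma \ref{lem:step}, we attach to it the $M$ points $u_{B_i}(x_j)$, $j\in J$, with the scales $s_{B_i}(x_j)$. If it is in case (2), we attach to it the single point $(u_{B_i}(x_j))_{j\in J}$ with the scale $s$.

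All these scales have different orders. Indeed, suppose that $s_{B_i}(x_j)$ and $s_{B_{i'}}(x_{j'})$ have the same order. If $j=j'$, then $i=i'$ by the lemma. If $j<j'$, then by (b) the same holds for all pairs $j<j'$. So both $B_i$ and $B_{i'}$ are in case (2), with scales of the same order, and again $i=i'$.

We can therefore apply Theorem \ref{thm:rank} to these points. The resulting vector $\xi$ satisfies
\[\rk\xi\geq M\codim V-C'\]
with $C'$ independent of $M$. But $\xi$ is obtained from $([\xi_\bB(x_j)])_{j\in J}$ by permuting the coordinates and multiplying them by real numbers. The class $[\gamma_\bB(x_j)]$ does not depend on $j$, so the tuple of these classes has rank at most $\dim A_\bB$. By \eqref{eq:upper},
\[\rk\xi\leq\dim A_\bB+M(\codim V-1).\]
For large $M$ the two bounds are incompatible. This proves Proposition \ref{prop:cover} and Theorem \ref{thm:pink}. \qed

\section{Proof of Theorem \ref{thm:main}}

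We first treat points. Note that the rank of $\Gamma_{sat}$ is at most $r$ times the rank of $\End(A)$.

\begin{lem}\label{lem:points}
There is $c=c(A,D)$ such that, if $\deg V\leq D$ and $\Gamma$ has rank $r$, the points $x\in V(K)$ with $\delta_\Gamma(\{x\})<\delta_\Gamma(V)$ lie in at most $c^{1+r}$ proper subvarieties of $V$ of degree at most $c$.
\end{lem}

\begin{proof}
Put $H=H_V$, fix $v\in V(K)$, and let $\Gamma'=(\Gamma+\Z v)_{sat}$. Let $x$ be a point as in the statement, and write $\langle\{x\}\rangle_\Gamma=\gamma+B$ with $\gamma\in\Gamma_{sat}$. Since $V\subset\gamma+B+H$, we have
\[\dim B<\delta_\Gamma(V)\leq\dim B+\dim H-\dim(B\cap H)-\dim V.\]
So $B\cap H$ has codimension greater than $\dim V$ in $H$. The point $x-v$ lies in $(\gamma-v+B)\cap H$. By Lemma \ref{lem:inter}, it therefore lies in $(\Gamma'\cap H)+H^{[\dim V+1]}$. We apply Proposition \ref{prop:cover} to the transverse subvariety $V-v$ of $H$ and to the group $\Gamma'\cap H$, which has rank $O(1+r)$. This suffices because $H$ belongs to a finite set.
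\end{proof}

We now prove Theorem \ref{thm:main} by induction on $\dim V$, for all $D$ simultaneously. The case of a point is trivial, and the degree bound is Lemma \ref{lem:degree}. An optimal subvariety for $V$ is optimal for every subvariety of $V$ that contains it. So it is enough to show that the $\Gamma$-optimal $W\neq V$ lie in at most $c^{1+r}$ proper subvarieties of $V$ of bounded degree.

By Lemma \ref{lem:degree}, the direction $H=H_W$ belongs to a finite set depending only on $A$ and $D$, and we may fix it. Let $\pi:A\to A/H$ be the quotient and put $f=\dim V-\dim\pi(V)$. The image $\pi(W)$ is a point. If $\dim W>f$, then $W$ lies in the set where the fibers of $\pi|_V$ have local dimension greater than $f$. This is a proper closed subset of $V$ of bounded degree.

Suppose that $\dim W\leq f$. Images of $\Gamma$-special cosets are $\pi(\Gamma_{sat})$-special, and preimages of $\pi(\Gamma_{sat})$-special cosets are $\Gamma$-special. Writing $\delta'$ for the defect relative to $\pi(\Gamma_{sat})$, we obtain
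\[\delta'(\pi(W))+\dim H-\dim W=\delta_\Gamma(W)<\delta_\Gamma(V)\leq\delta'(\pi(V))+\dim H-f.\]
Hence $\delta'(\pi(W))<\delta'(\pi(V))$. By Lemma \ref{lem:points} for $A/H$, the point $\pi(W)$ lies in one of at most $c^{1+r}$ proper subvarieties of $\pi(V)$ of bounded degree. The components of their preimages in $V$ are the required subvarieties. \qed

\end{document}
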